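\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\nh}{\nabla_h}
\newcommand{\divh}{\operatorname{div}_h}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lh}{\lvert\log h\rvert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\lm}{\lesssim_M}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title[Convergence of Dziuk's algorithm with linear elements]{Convergence of Dziuk's algorithm for the mean curvature flow of closed hypersurfaces:\\ Piecewise Linear Elements}
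\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dziuk's algorithm of 1990 approximates mean curvature flow by moving the vertices of a polyhedral surface. For closed surfaces, earlier convergence proofs require curved elements of degree at least three. We prove that the original piecewise linear algorithm converges, in every dimension and for arbitrary quasi-uniform initial meshes. If the mesh size $h$ and the time step $\tau$ satisfy $C_0h^2\le\tau\le h^\alpha$, with $\alpha\in(0,1]$ arbitrary, then the mesh stays regular on the whole given interval of smooth flow, and the error in Hausdorff distance is $O((h^2+\tau)\lh)$. For smaller time steps, and for the semidiscrete method, the same rate holds on an interval independent of $h$ and $\tau$, and afterwards as long as the mesh stays regular. We first obtain maximum norm estimates on the computed surface by localizing to flat domains. We then combine them with a duality argument to bound the error in the normal without a logarithmic loss in $h$.
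\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G(t)$, $0\le t\le T$, be a smooth family of closed, connected $d$-dimensional ($d\ge2$) hypersurfaces embedded in $\R^{d+1}$ that moves by \emph{mean curvature flow}. Thus $\G(t)$ is the image of $\G(0)$ under the flow map $X(\cdot,t)$, where
\begin{equation}\label{eq:mcf}
\partial_tX=(\Delta_{\G(t)}\id)\circ X,\qquad X(\cdot,0)=\id.
\end{equation}
\emph{Dziuk's algorithm} \cite{Dz90} approximates $\G(t_m)$, $t_m=m\tau$, by a polyhedral hypersurface $\G_h^m$. Let $S_h$ be the space of continuous piecewise linear functions on $\G_h^m$, and let $\nh$ be the tangential gradient. One finds $V^m\in S_h^{d+1}$ such that
\begin{equation}\label{eq:dziuk}
\int_{\G_h^m}V^m\cdot Y+\int_{\G_h^m}\nh(\id+\tau V^m):\nh Y=0,\qquad\forall Y\in S_h^{d+1},
\end{equation}
and sets $\G_h^{m+1}:=(\id+\tau V^m)(\G_h^m)$.

This scheme is the prototype of the parametric finite element methods used for curvature flows, free boundaries and membranes; see the surveys \cite{DDE,BGN}. Whether it converges for closed surfaces is a long-standing question, discussed for instance in \cite{KLL,Li21,BL24}. The difficulty is that \eqref{eq:mcf} is parabolic only in the normal direction. Nothing in the equation controls the tangential motion of the vertices, and yet every finite element estimate depends on the quality of the mesh.

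We answer the question by proving three facts:
\begin{itemize}
\item the algorithm converges as long as its mesh stays regular;
\item the mesh stays regular on all of $[0,T]$ if $\tau\ge C_0h^2$;
\item however small $\tau$ is, the mesh stays regular on an interval independent of $h$ and $\tau$.
\end{itemize}

Our starting point is the strategy of Benavides, Nochetto and Shakipov \cite{BNS} for elliptic equations on closed hypersurfaces of minimal regularity. They put the data in divergence form by duality, localize, and rewrite the equation in a flat domain, where the roughness of the surface becomes a roughness of the coefficients and Calder\'on--Zygmund theory applies. We use this strategy on the computed surface $\G_h^m$, which is only Lipschitz, with a discrete flat estimate in place of the continuous one.

\subsection{Preliminary notation}

All the $\G_h^m$ are realizations of one simplicial complex, with vertices $x_i^m$. We identify finite element functions that have the same nodal values, and write $\lambda_i$ for the nodal basis and $I_h$ for nodal interpolation. The discrete flow map $X_h^m:\G_h^0\to\G_h^m$ has nodal values $x_i^m$. On a polyhedral hypersurface, $(\cdot,\cdot)$ is the $L^2$ product, $\|\cdot\|_p$ is the $L^p$ norm, $\|z\|_{1,1}:=\|z\|_1+\|\nh z\|_1$, and $\divh$ is the tangential divergence on each simplex. The closest point projection onto $\G(t)$ is $\pi(\cdot,t)$, and $\nu(x,t)$ is the outer unit normal at $\pi(x,t)$.

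A polyhedral hypersurface is \emph{$(h,K)$-regular} if each of its simplices has diameter at most $Kh$ and contains a $d$-dimensional ball of radius $h/K$. Our only assumption on the initial mesh is the usual one:
\begin{equation}\label{eq:initial}
\begin{gathered}
\text{$\G_h^0$ is $(h,K_0)$-regular, its vertices lie on $\G(0)$,}\\
\text{and $\pi(\cdot,0):\G_h^0\to\G(0)$ is a homeomorphism.}
\end{gathered}
\end{equation}
This homeomorphism orients the complex. We denote by $n_h$ the resulting piecewise constant unit normal of $\G_h^m$.

\subsection{Background}

For curves, Dziuk \cite{Dz94} proved convergence of the semidiscrete method. The fully discrete method was treated by Li \cite{Li20} for higher order elements and by Ye and Cui \cite{YC} for linear elements. There are also error estimates for linear elements in related schemes for graphs \cite{DD} and for axisymmetric surfaces \cite{BDN}.

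For general closed surfaces, Kov\'acs, Li and Lubich \cite{KLL} proved convergence of a different method, which also evolves the normal and the mean curvature and uses elements of degree $k\ge2$. For Dziuk's formulation, Li \cite{Li21} (see also \cite{BL23}) proved convergence of the semidiscrete method for $k\ge6$. The closest result to ours is that of Bai and Li \cite{BL24}, who treat the fully discrete method in $\R^3$ for $k\ge3$ under a step size restriction. These proofs use a high order of consistency to pass from $L^2$-based bounds to $W^{1,\infty}$ bounds by inverse inequalities. We know of no earlier convergence result for \eqref{eq:dziuk} with $k=1$ on general closed surfaces, even for a short time.

Several ingredients below have antecedents besides \cite{BNS}. Measuring the error by the distance to $\G(t)$, which restores parabolicity, is the idea of \cite{BL24}. The integration by parts in Lemma~\ref{lem:variation} is familiar from the calibration method \cite{FHLS}. Weighted norms and duality are the classical tools for maximum norm estimates \cite{RS,SW}; see \cite{Dem} for a fixed smooth surface. Deriving a Lipschitz bound from a local energy inequality and large scale closeness to a smooth equation goes back to Avellaneda and Lin \cite{AL}; compare \cite{Dol} for finite elements.

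\subsection{Statement of the main results}

Fix the flow, $K_0\ge1$ and $\alpha\in(0,1]$. The constants in the following statements depend only on these data, unless we say otherwise.

\begin{thm}[convergence of Dziuk's algorithm]\label{thm:main}
There are positive constants $C_0$, $C$, $K$ and $h_0$ with the following property. Assume \eqref{eq:initial}, $h\le h_0$ and
\[
C_0h^2\le\tau\le h^\alpha.
\]
Then, for all $t_m\le T$, the hypersurface $\G_h^m$ is well defined and $(h,K)$-regular, the map $\pi(\cdot,t_m):\G_h^m\to\G(t_m)$ is a homeomorphism, and
\begin{align}
\operatorname{dist}_{\mathrm{Hausdorff}}\bigl(\G_h^m,\G(t_m)\bigr)&\le C(h^2+\tau)\lh,\label{eq:est-dist}\\
\|n_h-\nu(\cdot,t_m)\|_{L^\infty(\G_h^m)}&\le C(h+\tau\lh^3).\label{eq:est-normal}
\end{align}
Moreover, the error $\mathcal X^m:=X_h^m-I_hX(\cdot,t_m)$ in the flow map satisfies
\begin{equation}\label{eq:est-flow}
\|\mathcal X^m\|_\infty+(h+\sqrt\tau)\|\nh\mathcal X^m\|_\infty\le C(h+\tau\lh^3)\log^2(2+\tau/h^2).
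\end{equation}
\end{thm}

For $\tau=C_0h^2$ the surfaces converge at the rate $h^2\lh$, and the normals and vertex trajectories at the rate $h$. If $\tau/h^2\to\infty$, the flow map converges in $W^{1,\infty}$.

The lower bound on $\tau$ has a heuristic explanation. On an unstructured mesh the vertices are pushed tangentially with speed $O(h)$, in directions that vary from vertex to vertex. This could deform the simplices by an amount of order one. The implicit term in \eqref{eq:dziuk} averages the velocity over the length $\sqrt\tau$, and so suppresses the deformation when $\sqrt\tau\gg h$. Without the lower bound we have the following.

\begin{thm}[arbitrarily small time steps]\label{thm:small}
Assume \eqref{eq:initial} and $0<\tau\le h^\alpha$.
\begin{enumerate}
\item[(i)] For each $K\ge K_0$ there are $C,h_0>0$, depending also on $K$, with the following property. If $h\le h_0$, $t_n\le T$ and $\G_h^0,\dots,\G_h^{n-1}$ are $(h,K)$-regular, then for all $m\le n$ the map $\pi(\cdot,t_m):\G_h^m\to\G(t_m)$ is a homeomorphism and \eqref{eq:est-dist}--\eqref{eq:est-flow} hold.
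\item[(ii)] There are $T_0\in(0,T]$ and $h_0>0$ such that $\G_h^m$ is well defined and $(h,2K_0)$-regular whenever $h\le h_0$ and $t_m\le T_0$.
\end{enumerate}
\end{thm}

The \emph{semidiscrete method} is the ordinary differential equation in which the vertices move with the velocity given by \eqref{eq:dziuk} for $\tau=0$.

\begin{corollary}[semidiscrete method]\label{cor:semi}
Assume \eqref{eq:initial}. For small $h$, the semidiscrete solution exists on $[0,T_0]$ and satisfies \eqref{eq:est-dist}--\eqref{eq:est-flow} with $\tau=0$. The same estimates hold on any interval $[0,T']\subseteq[0,T]$ on which it is $(h,K)$-regular, with $C$ and $h_0$ depending also on $K$.
\end{corollary}

We do not decide whether the mesh can degenerate between $T_0$ and $T$ when $\tau<C_0h^2$.

Section~\ref{sec:geo} contains the geometric preliminaries, and Section~\ref{sec:fe} the maximum norm theory on a polyhedral hypersurface. The main results are proved in Section~\ref{sec:conv}. The two results that we take from the literature are stated in Appendices~\ref{app:dual} and~\ref{app:flat}.

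\section{Preliminaries on differential geometry}\label{sec:geo}

Fix $K\ge K_0$ and a parameter $M\ge1$, to be chosen in Section~\ref{subsec:proofs}. We write $A\lesssim B$ or $A=O(B)$ when the implied constant depends only on the flow, $K$ and $\alpha$. The symbols $\lm$, $O_M$ and $C_M$ allow a further dependence on $M$. We always assume $0<\tau\le h^\alpha$ and that $h$ is small, depending on all these data \emph{including} $M$. Set
\[
\eps:=h+\sqrt\tau,\qquad L:=1+\log(\eps/h),\qquad\eta:=h+\tau\lh^3,\qquad\mu:=L^2\eta/\eps.
\]
For any given constant $C_M$ and small $h$, we have
\begin{equation}\label{eq:scales}
C_M\eps^2\lh^2\le\eta\le\eps,\qquad L\le\lh,\qquad\mu\le\frac{(1+\log(\eps/h))^2}{\eps/h}+h^{\alpha/2}\lh^5\lesssim1.
\end{equation}

Let $\rho(\cdot,t)$ be the signed distance to $\G(t)$, positive outside. It is smooth in a space-time tube of fixed width, where $\nu=\nabla\rho$, $\pi=\id-\rho\nu$ and $D^2\rho\,\nu=0$. Put $P:=I-\nu\otimes\nu$ and $u:=-(\partial_t\rho)\nu$. Then $\partial_tX=u(X,t)$, and \eqref{eq:mcf} says that $\partial_t\rho=\Delta\rho$ on $\G(t)$. Hence
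\begin{equation}\label{eq:rho}
|\partial_t\rho-\Delta\rho|\lesssim|\rho|.
\end{equation}

\begin{definition}[closeness]\label{def:close}
A realization $\G_h$ of the complex is \emph{close} to $\G=\G(t)$ if it is $(h,2K)$-regular, $|\rho|\le2\eps$ and $|n_h-\nu|^2\le\eps$ on $\G_h$, and $\pi:\G_h\to\G$ is a homeomorphism.
\end{definition}

In this situation $\pi-\id=-\rho\nu$ has tangential derivative $O(\sqrt\eps)$ on each simplex, and the Jacobian of $\pi$ is $(n_h\cdot\nu)(1+O(|\rho|))=1+O(\eps)$. The \emph{lift} $\tilde z:=z\circ\pi^{-1}$ of a continuous piecewise smooth function $z$ therefore belongs to $W^{1,\infty}(\G)$, and its gradient is pointwise comparable to $\nh z$. In particular $\pi$ is uniformly bi-Lipschitz. The area of $\G_h\cap B_R(y)$ is thus $O(R^d)$, and is comparable to $R^d$ if $y\in\G_h$ and $R\le1$. Averaging over balls of radius comparable to $a\eps$ gives, for each $a\in(0,1)$,
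\begin{equation}\label{eq:interp}
\|z\|_\infty\le a\eps\|\nh z\|_\infty+C_a[z],\qquad\text{where}\quad[z]^2:=\sup_{y\in\R^{d+1}}\eps^{-d}\int_{\G_h\cap B_\eps(y)}|z|^2.
\end{equation}

The next lemma will propagate the last condition in Definition~\ref{def:close}.

\begin{lemma}[injectivity]\label{lem:degree}
Let $f$ be a continuous map of degree one from the complex to $\G$, whose restriction to each closed $d$-simplex is an orientation preserving smooth embedding. Then $f$ is a homeomorphism.
\end{lemma}

\begin{proof}
By \eqref{eq:initial} the complex is a closed oriented topological manifold. The map $f$ is onto and has finite fibers. Given $x$, let $\mathcal U$ be a neighborhood whose closure contains no other preimage of $f(x)$. There are points $y\in f(\mathcal U)$ arbitrarily near $f(x)$ that avoid the image of the $(d-1)$-skeleton. All their preimages count positively, so the local degree of $f$ at $x$ is at least one. The local degrees over a fiber add up to one. Hence $f$ is injective.
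\end{proof}

We now linearize the first variation of the area of $\G_h$. It is essential that the remainder is quadratic.

\begin{lemma}[first variation]\label{lem:variation}
Let $\G_h$ be close to $\G$ and put $\theta:=\|n_h-\nu\|_\infty$. Every continuous piecewise smooth field $Y:\G_h\to\R^{d+1}$ satisfies
\begin{equation}\label{eq:variation}
\Bigl|\int_{\G_h}\divh Y-\bigl(\nh\rho,\nh(\nu\cdot Y)\bigr)-(\Delta\rho,n_h\cdot Y)\Bigr|\lesssim\theta^2\|Y\|_{1,1}.
\end{equation}
In particular,
\begin{equation}\label{eq:crude}
\Bigl|\int_{\G_h}\divh Y\Bigr|\lesssim\|Y\|_1+\theta\|\nh Y\|_1.
\end{equation}
\end{lemma}

\begin{proof}
The field $Z:=(\nu\cdot n_h)Y-(Y\cdot n_h)\nu$ is tangential to each simplex. Let $F$ be a $(d-1)$-face of a simplex, with outer conormal $c$. Then $Z\cdot c$ is the determinant, in the orthonormal basis $(n_h,c)$, of the projections of $\nu$ and $Y$ to the plane $F^\perp$. The two simplices that share $F$ give oppositely oriented bases. The fluxes therefore cancel, and $\int_{\G_h}\divh Z=0$.

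Put $\xi:=\nh\rho=\nu-(\nu\cdot n_h)n_h$, so that $|\xi|\le\theta$. Since $\divh\nu=\Delta\rho-n_h\cdot D^2\rho\,n_h$, the product rule gives
\[
\divh Z=(\nu\cdot n_h)\divh Y-n_h\cdot\partial_\xi Y+Y\cdot D^2\rho\,n_h-(Y\cdot n_h)\Delta\rho.
\]
Here $\nu\cdot n_h=1+O(\theta^2)$ and
\[
n_h\cdot\partial_\xi Y=\partial_\xi(\nu\cdot Y)-Y\cdot D^2\rho\,\xi+O(\theta^2|\nh Y|).
\]
Finally, $D^2\rho\,(\xi+n_h)=(1-\nu\cdot n_h)D^2\rho\,n_h=O(\theta^2)$. Integration yields \eqref{eq:variation}, and \eqref{eq:crude} follows from $|\nh\rho|\le\theta$.
\end{proof}

\section{Finite element spaces on \texorpdfstring{$\G_h$}{the discrete surface}}\label{sec:fe}

In this section $\G_h$ is close to $\G=\G(t)$. We study the bilinear form that defines the velocity in \eqref{eq:dziuk}, together with a pair of scaled norms:
\[
b(z,\psi):=(z,\psi)+\tau(\nh z,\nh\psi),\qquad\tn z:=\|z\|_\infty+\eps\|\nh z\|_\infty,\qquad\|\psi\|_*:=\|\psi\|_1+\eps\|\nh\psi\|_1.
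\]
Note that $|b(z,\psi)|\le\tn z\,\|\psi\|_*$. We use interpolation estimates, inverse inequalities and the equivalence of norms on a single simplex without comment.

\subsection{Products and weights}

Let $z\in S_h$, and let $Q$ be a function with Lipschitz constant $\beta$ on a simplex $\sigma$. For fixed $x\in\sigma$ we have $I_h(Qz)-Q(x)z=\sum_i(Q(x_i)-Q(x))z(x_i)\lambda_i$. Thus, on $\sigma$,
\begin{equation}\label{eq:product}
|I_h(Qz)-Qz|\lesssim h\beta\max_\sigma|z|,\qquad|\nh I_h(Qz)-Q\nh z|\lesssim\beta\max_\sigma|z|.
\end{equation}
The same holds for matrix-valued $Q$ and vector-valued $z$. If $|Q|+\beta\lesssim1$, it follows that $z\mapsto I_h(Qz)$ is bounded in each of the norms $\tn\cdot$, $\|\cdot\|_*$ and $\|\cdot\|_{1,1}$. Moreover,
\begin{equation}\label{eq:comm}
\bigl|b(I_h(Qz),\psi)-b(z,I_h(Q^T\psi))\bigr|\lesssim\eps\tn z\,\|\psi\|_*,
\end{equation}
because \eqref{eq:product} bounds the left side by a multiple of $(h\|z\|_\infty+\tau\|\nh z\|_\infty)\|\psi\|_1+\tau\|z\|_\infty\|\nh\psi\|_1$.

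For $y\in\R^{d+1}$ and $\eps\le r\le1$ we use the weight $w(x)=w_y(x):=\exp(-|x-y|/r)$. We have $\|w\|_2^2\lesssim r^d$, and $\|I_h(wz)\|_2$ is comparable to $\|wz\|_2$. For $v,z\in S_h$ and $\psi:=I_h(w^2z)$, estimate \eqref{eq:product} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:weights}
\begin{gathered}
\bigl|(v,\psi)-(I_h(wv),I_h(wz))\bigr|\lesssim\frac hr\|wv\|_2\|wz\|_2,\qquad\|w^{-1}\nh\psi-w\nh z\|_2\lesssim\frac1r\|wz\|_2,\\
\|\psi\|_1\lesssim r^{d/2}\|wz\|_2,\qquad\|\nh\psi\|_1\lesssim r^{d/2}\bigl(\|w\nh z\|_2+r^{-1}\|wz\|_2\bigr).
\end{gathered}
\end{equation}

\subsection{Maximum norm estimates}

The following proposition is a discrete counterpart, for $p=\infty$, of the $W^{1,p}$ estimate in \cite[Theorem 1.1]{BNS}. No logarithm multiplies the term in $q$.

\begin{proposition}[$W^{1,\infty}$ estimate]\label{prop:W1inf}
Let $z\in S_h$, let $q$ be continuous and piecewise smooth, and suppose that
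\[
|(\nh(z+q),\nh\psi)|\le a_0\|\psi\|_1+a_1\|\nh\psi\|_1,\qquad\forall\psi\in S_h.
\]
Then $\|\nh z\|_\infty\lesssim[\nh z]+\|\nh q\|_\infty+\eps a_0+La_1$.
\end{proposition}

\begin{proof}
If $\eps/h$ is bounded, the first term on the right suffices. We may therefore assume that $\eps/h$ exceeds a large constant.

\step{Step 1: Flattening.} Fix $x_0\in\G_h$ and project orthogonally onto the tangent plane of $\G$ at $\pi(x_0)$, which we identify with $\R^d$ with origin $\pi(x_0)$. We have $\G_h=\{p+\tilde\rho(p)\nu(p):p\in\G\}$, and $\tilde\rho\nu$ has Lipschitz constant $O(\sqrt\eps)$. Hence a neighborhood of $x_0$ in $\G_h$ is a graph over $B_{4\eps}\subset\R^d$, with slope $O(\sqrt\eps)$. The projection is affine, so it turns the mesh into a flat quasi-uniform mesh and $S_h$ into the usual piecewise linear space. The Dirichlet form acquires a coefficient matrix $I+O(\eps)$. For piecewise linear $\psi$ supported in $B_{2\eps}$ we obtain
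\[
\Bigl|\int\nabla(z+q)\cdot\nabla\psi\Bigr|\lesssim a_0\|\psi\|_1+a_1'\|\nabla\psi\|_1,\qquad a_1':=a_1+\eps\|\nh(z+q)\|_\infty.
\]

\step{Step 2: Divergence form.} By the Hahn--Banach theorem this functional equals $\int f\psi+F\cdot\nabla\psi$, where $f$ and $F$ vanish outside $B_{2\eps}$, $\|f\|_\infty\lesssim a_0$ and $\|F\|_\infty\lesssim a_1'$. Only the means of $F$ over the simplices contained in $B_{2\eps}$ matter. On each of these simplices we replace $F$ by a multiple of the bubble function with the same mean, and elsewhere by zero. Then also $\|\nabla F\|_\infty\lesssim a_1'/h$.

Let $v$ be the Newtonian potential that solves $-\Delta v=f-\operatorname{div}F$. In the formula for $\nabla v$, split the integral containing $F$ at distance $h$ from the pole, and integrate by parts in the outer region. This gives
\[
\|\nabla v\|_{L^\infty(B_{2\eps})}\lesssim\eps\|f\|_\infty+h\|\nabla F\|_\infty+\Bigl(1+\int_h^{4\eps}\frac{ds}s\Bigr)\|F\|_\infty\lesssim\eps a_0+La_1'.
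\]

\step{Step 3: The flat estimate.} We have $\int\nabla(v-q-z)\cdot\nabla\psi=0$ for all $\psi$ as above. Proposition~\ref{prop:flat} bounds $|\nh z|$ near $x_0$ by a multiple of $[\nh z]+\|\nh q\|_\infty+\eps a_0+La_1'$. Take the supremum over $x_0$. Since $\eps L\to0$ as $h\to0$, the term $\eps L\|\nh z\|_\infty$ can be absorbed.
\end{proof}

\begin{proposition}[inf-sup condition]\label{prop:infsup}
If $z\in S_h$ and $|b(z,\psi)|\le A\|\psi\|_*$ for all $\psi\in S_h$, then $\tn z\lesssim LA$.
\end{proposition}

\begin{proof}
Take $\psi=I_h(w_y^2z)$, with $r$ a large fixed multiple of $\eps$. By \eqref{eq:weights} and the inverse inequality,
\[
\|wz\|_2^2+\eps^2\|w\nh z\|_2^2\lesssim b(z,\psi)\lesssim A\eps^{d/2}\bigl(\|wz\|_2+\eps\|w\nh z\|_2\bigr).
\]
As $y$ is arbitrary, $[z]+\eps[\nh z]\lesssim A$. This proves the claim if $\tau\le h^2$. Otherwise $\eps^2\le4\tau$, and Proposition~\ref{prop:W1inf} applies with $q=0$, $a_0=(A+\|z\|_\infty)/\tau$ and $a_1=\eps A/\tau$. It gives $\eps\|\nh z\|_\infty\lesssim LA+\|z\|_\infty$. We conclude by \eqref{eq:interp} with $a$ small.
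\end{proof}

\section{The convergence theory}\label{sec:conv}

On $\G_h^m$ we split the distance function into a finite element function and an interpolation error:
\begin{equation}\label{eq:split}
\rho(\cdot,t_m)=e^m+q^m,\qquad e^m:=I_h\rho(\cdot,t_m),\qquad\|q^m\|_\infty+h\|\nh q^m\|_\infty\lesssim h^2.
\end{equation}
We also write $\dot e^m:=(e^{m+1}-e^m)/\tau$. The proof is an induction on the following property.

\begin{definition}[admissible step]
Step $m$ is \emph{admissible} if $\G_h^m$ is $(h,K)$-regular and close to $\G(t_m)$, and
\[
\|e^m\|_\infty\le\eta,\qquad\|\nh e^m\|_\infty\le M\eta.
\]
\end{definition}

Where $n_h\cdot\nu>0$ we have $|n_h-\nu|\le\sqrt2|\nh\rho|$. Hence step $0$ is admissible, because $e^0=0$, and every admissible step satisfies
\begin{equation}\label{eq:theta}
\|n_h-\nu\|_\infty\lm\eta.
\end{equation}

\subsection{Analysis of one step}

In this subsection all quantities are taken on $\G_h^m$ at time $t_m$, and we omit the index $m$ where possible. The error in the velocity and its two components are
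\[
W:=V-I_hu,\qquad W^\top:=I_h(PW),\qquad W^\perp:=I_h(\nu\cdot W),
\]
so that $W=W^\top+I_h(\nu W^\perp)$. Let $C_*$ be the maximum of $|\nabla u|$ in the tube. It depends only on the flow.

\begin{proposition}[one step of the algorithm]\label{prop:step}
Let step $m$ be admissible and $t_{m+1}\le T$.
\begin{enumerate}
\item[(i)] We have $\tn W\lm\mu$ and $\tn{W^\top}\lm\eps\mu$.
\item[(ii)] The hypersurface $\G_h^{m+1}$ is close to $\G(t_{m+1})$. Every unit vector $\xi$ tangent to a simplex of $\G_h^m$ satisfies
\begin{equation}\label{eq:stretch}
\bigl|\log|\xi+\tau\partial_\xi V|\bigr|\le\tau(C_*+C_M\mu).
\end{equation}
\item[(iii)] We have $\tn{\dot e^m}\lm1$, and for all $\psi\in S_h$,
\begin{equation}\label{eq:error}
(\dot e^m,\psi)+(\nh(e^{m+1}+q^m),\nh\psi)=R^m(\psi),\qquad|R^m(\psi)|\lm(\|e^m\|_\infty+\eps^2)\|\psi\|_{1,1}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
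\step{Step 1: The residual.} For $Y\in S_h^{d+1}$, the scheme \eqref{eq:dziuk} reads
\[
b(W,Y)=-\int_{\G_h}\divh Y-(I_hu,Y)-\tau(\nh I_hu,\nh Y).
\]
To the first term we apply \eqref{eq:variation}, with $\theta\lm\eta$. There we replace $\nu\cdot Y$ by its interpolant, using $\|\nh(\nu\cdot Y-I_h(\nu\cdot Y))\|_1\lesssim h\|Y\|_{1,1}$. In the second term, \eqref{eq:rho} and \eqref{eq:split} give $I_hu=-(\Delta\rho)\nu+O(\|e\|_\infty+h^2)$. For the third, apply \eqref{eq:crude} to the field $\sum_kY_k\nabla u_k$ and use $|\nh(u-I_hu)|\lesssim h$. This shows that $|(\nh I_hu,\nh Y)|\lm\|Y\|_1+\eta\|\nh Y\|_1$. Since $h\le\eta\le\eps$ and $\tau\le\eps^2$, we arrive at
\begin{multline}\label{eq:residual}
\bigl|b(W,Y)+(\nh\rho,\nh I_h(\nu\cdot Y))+(\Delta\rho,(n_h-\nu)\cdot Y)\bigr|\\
\lm(\|e\|_\infty+\eps^2)\|Y\|_1+\eps\eta\|\nh Y\|_1.
\end{multline}

\step{Step 2: The velocity.} For general $Y$, \eqref{eq:residual} gives $|b(W,Y)|\lm(\eta/\eps)\|Y\|_*$. Proposition~\ref{prop:infsup}, applied to each component, yields
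\[
\tn W\lm L\eta/\eps\le\mu.
\]
For $Y=I_h(P\phi)$ with $\phi\in S_h^{d+1}$ we have $I_h(\nu\cdot Y)=0$. Then \eqref{eq:residual} gives the better bound $|b(W,Y)|\lm\eta\|\phi\|_*$. By \eqref{eq:comm},
\[
|b(W^\top,\phi)|\lm(\eta+\eps\tn W)\|\phi\|_*\lm L\eta\|\phi\|_*.
\]
A second use of Proposition~\ref{prop:infsup} yields $\tn{W^\top}\lm L^2\eta=\eps\mu$. This proves (i). In particular $\tn V\lm1$.

\step{Step 3: The new mesh.} By \eqref{eq:product} and (i),
\[
\partial_\xi V=\partial_\xi u+O(h)+\partial_\xi W^\top+\nu\,\partial_\xi W^\perp+O(\|W\|_\infty)=\partial_\xi u+\nu\,\partial_\xi W^\perp+O_M(\mu).
\]
Now $|\xi\cdot\nu|\lm\eta\le\eps$ and $|\partial_\xi W^\perp|\lm\mu/\eps$. Therefore
\[
|\xi\cdot\partial_\xi V|\le C_*+C_M\mu,\qquad\tau|\partial_\xi V|^2\lm\tau+\mu^2\lesssim\mu.
\]
Expanding $|\xi+\tau\partial_\xi V|^2$ gives \eqref{eq:stretch}. It follows that $\G_h^{m+1}$ is $(h,2K)$-regular.

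For $0\le s\le\tau$, the map $\id+sV$ moves points by $O_M(\tau)$ and tilts the simplices by $O(\tau\|\nh V\|_\infty)=O_M(\eps)$. On its image, at time $t_m+s$, we thus have $|\rho|\le2\eps$ and $|n_h-\nu|^2\le\eps$. The maps $\pi(\cdot,t_m+s)\circ(\id+sV)$ therefore form a homotopy, and each is an orientation preserving embedding on every simplex. The first has degree one, so the last is a homeomorphism by Lemma~\ref{lem:degree}. This proves (ii).

\step{Step 4: The error equation.} Take $Y=I_h(\nu\psi)$ in \eqref{eq:residual}, so that $I_h(\nu\cdot Y)=\psi$. Write $\nu_i=\nu(x_i)$. On a simplex containing $x_i$, both $n_h\cdot\nu_i$ and $\nu\cdot\nu_i$ equal $1+O_M(\eta^2)$. Hence $\|(n_h-\nu)\cdot Y\|_1\lm\eta^2\|\psi\|_1$, and
\begin{equation}\label{eq:normal}
|b(W,Y)+(\nh\rho,\nh\psi)|\lm(\|e\|_\infty+\eps^2)\|\psi\|_{1,1}.
\end{equation}
Since $I_h(\nu\cdot W^\top)=0$, estimate \eqref{eq:comm} and (i) give $|b(W^\top,Y)|\lm\eps^2\|\psi\|_*$. Furthermore,
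\[
b(W^\perp,\psi)-b(I_h(\nu W^\perp),Y)=\frac12\sum_{i,j}b(\lambda_i,\lambda_j)|\nu_i-\nu_j|^2W^\perp(x_i)\psi(x_j)=O_M(\eps^2\|\psi\|_1),
\]
because only neighboring vertices contribute and $|b(\lambda_i,\lambda_j)|\lesssim\eps^2h^{d-2}$. We may thus replace $b(W,Y)$ by $b(W^\perp,\psi)$ in \eqref{eq:normal}.

Finally, $\partial_t\rho+\nu\cdot u=0$. Taylor's formula therefore gives $\dot e=W^\perp+\tau\omega$, where $\omega\in S_h$ has the nodal values
\[
\int_0^1(1-s)\bigl((\partial_t+V_i\cdot\nabla)^2\rho\bigr)(x_i+s\tau V_i,t_m+s\tau)\,ds,\qquad V_i:=V(x_i).
\]
This is a uniformly smooth function of $(x_i,V_i)$, so $\tn V\lm1$ implies $\tn\omega\lm1$. Hence $\tn{\dot e}\lm1$, and \eqref{eq:normal} also holds with $b(\dot e,\psi)$ in place of $b(W,Y)$. Since $\tau\dot e^m+\rho=e^{m+1}+q^m$, this is \eqref{eq:error}.
\end{proof}

By \eqref{eq:stretch}, the Jacobian of $\id+\tau V$ is $1+O_M(\tau)$, and gradients on $\G_h^m$ and $\G_h^{m+1}$ agree in size up to a factor $2$. We introduce the following function on $\G_h^m$, and record two consequences of (iii):
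\begin{equation}\label{eq:U}
U^m:=|\nh e^{m+1}|+\eps|\dot e^m|,\qquad\|U^m\|_\infty\lm\eps,\qquad\|e^{m+1}\|_\infty\lm\|e^m\|_\infty+\eps^2.
\end{equation}

\subsection{Duality and the distance estimate}

In this subsection and the next, $t_n\le T$ and steps $0,\dots,n-1$ are admissible. Equation \eqref{eq:error} is a discrete heat equation on a mesh whose motion may be rough. We compare it with the heat equation on the smooth hypersurfaces $\G(t)$.

Let $\eps\le\ell\le1$ and $y\in\G(t_k)$. A smooth function $f_0$ on $\G(t_k)$ is an \emph{$\ell$-bump at $y$} if it is supported in $B_{2\ell}(y)$ and its derivatives of order $i\le3$ are $O(\ell^{-d-i})$. Put $g_s(x):=s^{-d}\exp(-|x-y|/s)$, and note that $\int_{\G_h^m}g_s\lesssim1$.

\begin{lemma}[duality]\label{lem:duality}
Let $k\le n$, let $f_0$ be an $\ell$-bump at $y\in\G(t_k)$, and set $s_m:=(t_k-t_m+\ell^2)^{1/2}$. Then
\begin{multline}\label{eq:duality}
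\Bigl|\int_{\G(t_k)}\tilde e^kf_0\Bigr|\le C\eps\|e^k\|_\infty\\
+\sum_{m<k}\tau\Bigl(\frac\ell{s_m}\Bigr)^j\biggl(\frac C{s_m^2}\int_{\G_h^m}(\eps U^m+h^2)g_{s_m}+\frac{C_M}{s_m}\bigl(\|e^m\|_\infty+\eps^2\bigr)\biggr)
\end{multline}
for $j=0$, and also for $j=1$ if $\int_{\G(t_k)}f_0=0$. The constant $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $f$ solve the backward heat equation of Appendix~\ref{app:dual} with $f(\cdot,t_k)=f_0$, and put $\varphi(x,t):=f(\pi(x,t),t)$. Fix $m<k$ and set $\Phi_i:=(\ell/s_m)^js_m^{-i}g_{s_m}$. By \eqref{eq:dual-bounds}, and since $\tau\le\eps^2\le\ell^2$, we have
\[
|\nabla^i\varphi|\lesssim\Phi_i\quad(i\le2),\qquad|\partial_t\varphi|\lesssim\Phi_2
\]
within distance $\eps$ of $\G_h^m$, for $t_m\le t\le t_{m+1}$. The $\Phi_i$ vary by bounded factors over distances $O(\eps)$, and $\Phi_0+\eta\Phi_2\lesssim\Phi_1$.

The value of $\partial_t\varphi+\Delta\varphi$ at $x$ is a differential expression in $f$ at $\pi(x,t)$. Its coefficients are smooth in $x$, the coefficient of the time derivative is one, and it vanishes for $x\in\G(t)$. Hence it is $O(|\rho|\Phi_2)$. Also $\Delta\varphi-\divh\nabla\varphi=n_h\cdot D^2\varphi\,n_h$, while $\nu\cdot D^2\varphi\,\nu=0$. By \eqref{eq:theta} and $\tau\le\eta$, it follows that on $\G_h^m\times[t_m,t_{m+1}]$
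\begin{equation}\label{eq:almost}
|\partial_t\varphi+\divh\nabla\varphi|\lm\eta\Phi_2\lesssim\Phi_1.
\end{equation}

Let $\varphi^m:=\varphi(\cdot,t_m)$, let $\bar\varphi$ be the mean of $\varphi$ over $[t_m,t_{m+1}]$, and put $J^m:=\int_{\G_h^m}e^m\varphi^m$. If $\mathcal J$ denotes the Jacobian of $\id+\tau V$, then \eqref{eq:almost} gives
\[
\varphi^{m+1}(x+\tau V)\mathcal J-\varphi^m(x)=-\tau\divh\nabla\bar\varphi+O_M(\tau\Phi_1).
\]
Write $\approx$ for equality up to $O_M\bigl((\|e^m\|_\infty+\eps^2)\int_{\G_h^m}\Phi_1\bigr)$. Pulling $J^{m+1}$ back to $\G_h^m$ and using \eqref{eq:U}, we find
\[
\tau^{-1}(J^{m+1}-J^m)\approx(\dot e^m,\varphi^m)-(e^{m+1},\divh\nabla\bar\varphi).
\]
The function $z:=e^{m+1}+q^m$ satisfies $|z|\lm\|e^m\|_\infty+\eps^2$ and $|\nh z|\lm\eps$. So \eqref{eq:crude} gives $\int\divh(z\nabla\bar\varphi)\approx0$, that is, $-(z,\divh\nabla\bar\varphi)\approx(\nh z,\nh\bar\varphi)$. Also $R^m(I_h\bar\varphi)\approx0$. Subtracting \eqref{eq:error} with $\psi=I_h\bar\varphi$, we obtain
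\[
\tau^{-1}(J^{m+1}-J^m)\approx(\dot e^m,\varphi^m-I_h\bar\varphi)+(\nh z,\nh(\bar\varphi-I_h\bar\varphi))+(q^m,\divh\nabla\bar\varphi).
\]
Here $|\varphi^m-I_h\bar\varphi|\lesssim\eps^2\Phi_2$ and $|\nh(\bar\varphi-I_h\bar\varphi)|\lesssim h\Phi_2$. The right side is therefore $O(\int(\eps U^m+h^2)\Phi_2)$. Now sum over $m$. We have $J^0=0$, and $J^k$ differs from $\int\tilde e^kf_0$ by $O(\eps\|e^k\|_\infty)$, because the Jacobian of $\pi$ is $1+O(\eps)$.
\end{proof}

We apply the lemma to local averages. Fix a smooth $\zeta\ge0$ that is supported in $[-1,1]$ and equals one near $0$. For $y\in\G(t_k)$, let $\zeta_y$ be the multiple of $\zeta(|\cdot-y|/\ell)$ with integral one over $\G(t_k)$. Define
\[
\bar e^k(y):=\int_{\G(t_k)}\tilde e^k\zeta_y.
\]

\begin{proposition}[distance estimate]\label{prop:dist}
We have $\|e^k\|_\infty\lm\eps^2\lh$ for all $k\le n$.
\end{proposition}

\begin{proof}
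Take $\ell=\eps$, $f_0=\zeta_y$ and $j=0$. By \eqref{eq:U}, both $|\tilde e^k-\bar e^k|$ and $\eps U^m+h^2$ are $O_M(\eps^2)$. Moreover $\sum_m\tau s_m^{-2}\lesssim\lh$. After absorbing its first term, \eqref{eq:duality} gives
\[
\|e^k\|_\infty\lm\eps^2\lh+\sum_{m<k}\tau(t_k-t_m)^{-1/2}\|e^m\|_\infty.
\]
Multiply by $\exp(-\gamma t_k)$ and maximize over $k$. Since $\sum_{i\ge1}\tau t_i^{-1/2}\exp(-\gamma t_i)\lesssim\gamma^{-1/2}$, the sum is absorbed for $\gamma$ large, depending on $M$.
\end{proof}

\subsection{The gradient estimate}

The next proposition closes the induction. Its constant must not depend on $M$.

\begin{proposition}[gradient estimate]\label{prop:grad}
There is $M_0\ge1$, depending only on the flow, $K$ and $\alpha$, such that $\|\nh e^k\|_\infty\le M_0\eta$ for all $k\le n$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:dist} and \eqref{eq:scales}, for small $h$,
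\begin{equation}\label{eq:Rsmall}
|R^m(\psi)|\le\eta\lh^{-1}\|\psi\|_{1,1}.
\end{equation}
We use two lengths, $r=\Lambda\eps$ and $\ell=\delta r$. We will first choose $\delta\in(0,1)$ small and then $\Lambda\ge1/\delta$ large, both independently of $M$. In Steps 1--3 the constants depend on neither, except for those denoted $C_\delta$. Define
\begin{gather*}
G:=\max_{k\le n}\ \sup\bigl\{\ell^{-1}|\bar e^k(y)-\bar e^k(y')|:\ y,y'\in\G(t_k),\ |y-y'|\le\ell\bigr\},\\
N^2:=\sup_{y,\mathcal I}\ r^{-d-2}\sum_{m<n,\ t_m\in\mathcal I}\tau\|w_yU^m\|_2^2,
\end{gather*}
where $y\in\R^{d+1}$ in the second line and $\mathcal I$ ranges over the intervals of length $r^2$. We will bound $N$ by $G$ with an energy estimate, and $G$ by a small multiple of $N$ with duality.

\step{Step 1: A local energy inequality.} Fix $y\in\R^{d+1}$ and $w=w_y$, and let
\[
E^m:=\min_{c\in\R}\|I_h(w(e^m-c))\|_{L^2(\G_h^m)}^2.
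\]
Let $m<n$, let $c^m$ attain this minimum, and put $z:=e^{m+1}-c^m$. We work on $\G_h^m$. Test \eqref{eq:error} with $I_h(w^2\dot e^m)$. For large $\Lambda$, estimates \eqref{eq:weights} and \eqref{eq:Rsmall} and the inverse inequality give
\begin{equation}\label{eq:edot}
h\|w\dot e^m\|_2\lesssim\|w\nh z\|_2+\eta r^{d/2}.
\end{equation}
Next test with $I_h(w^2z)$, and use the identity
\[
2(I_h(w\dot e^m),I_h(wz))=\tau^{-1}\bigl(\|I_h(wz)\|_2^2-E^m\bigr)+\tau\|I_h(w\dot e^m)\|_2^2.
\]
With $B:=r^{-1}\|wz\|_2+\eta r^{d/2}$, estimates \eqref{eq:weights}, \eqref{eq:Rsmall} and \eqref{eq:edot} yield
\[
\tau^{-1}\bigl(\|I_h(wz)\|_2^2-E^m\bigr)+\tau\|I_h(w\dot e^m)\|_2^2+2\|w\nh z\|_2^2\le CB\bigl(\|w\nh z\|_2+B\bigr).
\]
On passing to $\G_h^{m+1}$, the nodal values of $w$ and the volumes of the simplices change by factors $1+O_M(\tau/r)$. Since $r\to0$ as $h\to0$, this gives $E^{m+1}\le(1+\tau r^{-2})\|I_h(wz)\|_2^2$. We now use Young's inequality, \eqref{eq:edot} and $\eps^2\le2(h^2+\tau)$, and find $c_0>0$ such that
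\begin{equation}\label{eq:energy}
\tau^{-1}(E^{m+1}-E^m)+2c_0\|wU^m\|_2^2\le Cr^{-2}\|wz\|_2^2+C\eta^2r^d.
\end{equation}

\step{Step 2: Bound for $N$.} By the triangle inequality and the minimality of $c^m$,
\[
\|wz\|_2^2\lesssim E^m+\tau^2\|w\dot e^m\|_2^2\lesssim E^{m+1}+\eps^2\|wU^m\|_2^2.
\]
Let $y_*$ be a point of $\G(t_{m+1})$ nearest to $y$. For $x\in\G(t_{m+1})$ we have $|x-y_*|\le2|x-y|$. A chain of points along a geodesic thus gives
\[
|\bar e^{m+1}(x)-\bar e^{m+1}(y_*)|\lesssim G(\ell+|x-y|).
\]
We estimate $\tilde e^{m+1}-\bar e^{m+1}$ by the Poincar\'e inequality on balls of radius $O(\ell)$, on which $w$ varies by a bounded factor. Together, these bounds give
\[
E^{m+1}\lesssim\ell^2\|wU^m\|_2^2+G^2r^{d+2}.
\]
Consequently $r^{-2}(\|wz\|_2^2+E^{m+1})\lesssim(\delta^2+\Lambda^{-2})\|wU^m\|_2^2+G^2r^d$. We fix $\delta$ so small that, for all large $\Lambda$, inequality \eqref{eq:energy} becomes
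\[
\tau^{-1}(E^{m+1}-E^m)+r^{-2}E^{m+1}+c_0\|wU^m\|_2^2\le C(G^2+\eta^2)r^d.
\]
Since $E^0=0$, induction gives the first of the following bounds. Summation over $t_m\in\mathcal I$ then gives the second:
\begin{equation}\label{eq:N}
E^k\lesssim(G^2+\eta^2)r^{d+2}\quad(k\le n),\qquad N\lesssim G+\eta.
\end{equation}

\step{Step 3: Bound for $G$.} Apply Lemma~\ref{lem:duality} with $f_0=\zeta_y-\zeta_{y'}$ and $j=1$, and divide by $\ell$. By Proposition~\ref{prop:dist}, the terms containing $\|e^k\|_\infty$ or $C_M$ contribute $O_M(\eps^2\lh^2)$, which is at most $\eta$. The term $h^2$ contributes $O(h^2/\ell)=O(\eta)$. Therefore
\begin{equation}\label{eq:G}
\ell^{-1}|\bar e^k(y)-\bar e^k(y')|\lesssim\eta+\eps\sum_{m<k}\tau s_m^{-3}\int_{\G_h^m}U^mg_{s_m}.
\end{equation}
Group the indices $m$ according to $pr^2<t_k-t_m\le(p+1)r^2$, with $p=0,1,\dots$, and set $S_p:=r\sqrt{p+2}$. In group $p$ we have $\delta S_p/2\le s_m\le S_p$. Hence $s_m^{-3}g_{s_m}\le C_\delta S_p^{-3}g_{S_p}$.

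Partition $\R^{d+1}$ into cubes $\mathcal Q$ of side $r$. The Cauchy--Schwarz inequality gives
\[
\sum_{m\text{ in group }p}\tau\int_{\G_h^m\cap\mathcal Q}U^m\lesssim r^{d+2}N.
\]
The hypersurfaces of one group lie within distance $O(r)$ of a single $\G(t)$. So the cubes that meet them satisfy $\sum_{\mathcal Q}r^d\sup_{\mathcal Q}g_{S_p}\lesssim1$. The sum in \eqref{eq:G} is thus at most $C_\delta\sum_pS_p^{-3}r^2N\le C_\delta N/r$. This proves
\[
G\le C\eta+C_\delta\Lambda^{-1}N.
\]
We fix $\Lambda$ large and combine this with \eqref{eq:N}. The result is
\begin{equation}\label{eq:meso}
N\lesssim\eta,\qquad E^k\lesssim\eta^2\eps^{d+2}\quad\text{for all $k\le n$ and all $y$}.
\end{equation}

\step{Step 4: The pointwise bound.} Suppose first that $\tau\le h^2$, so that $\eps\le2h$. For a simplex of $\G_h^k$, choose $y$ in that simplex. The bound for $E^k$ and the inverse inequality give $|\nh e^k|\lesssim\eta$ there.

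Suppose now that $\tau>h^2$, so that $\tau$, $\eps^2$ and $r^2$ are comparable. Keeping a single term in the definition of $N$, we get $[U^m]\lesssim\eta$ from \eqref{eq:meso}. Put $\Theta:=\max_{k\le n}\|\nh e^k\|_\infty$. By \eqref{eq:interp},
\[
\eps\|\dot e^m\|_\infty\le a\eps^2\|\nh\dot e^m\|_\infty+C_a\eps[\dot e^m]\lesssim a\Theta+C_a\eta.
\]
Apply Proposition~\ref{prop:W1inf} to \eqref{eq:error}, with $z=e^{m+1}$, $q=q^m$, $a_0=\|\dot e^m\|_\infty+\eta$ and $a_1=\eta\lh^{-1}$. Since $\|\nh q^m\|_\infty\lesssim h$ and $La_1\le\eta$, maximizing over $m<n$ gives $\Theta\lesssim a\Theta+(1+C_a)\eta$. A small choice of $a$ completes the proof.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proofs}

Given $K$, we now take $M:=M_0$ from Proposition~\ref{prop:grad}. From here on, $C_M$ depends only on the flow, $K$ and $\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
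\step{Step 1: Distance and normal.} Suppose that steps $0,\dots,m-1$ are admissible, where $m\le n$. Then $\G_h^m$ is close to $\G(t_m)$ by Proposition~\ref{prop:step}. Propositions~\ref{prop:dist} and~\ref{prop:grad} give
\[
\|e^m\|_\infty\le C_M\eps^2\lh\le\eta,\qquad\|\nh e^m\|_\infty\le M\eta.
\]
So step $m$ is admissible as soon as $\G_h^m$ is $(h,K)$-regular. Under the hypothesis of (i), induction gives these bounds for all $m\le n$. Estimates \eqref{eq:est-dist} and \eqref{eq:est-normal} follow from \eqref{eq:split} and the surjectivity of $\pi$.

\step{Step 2: The flow map.} The smooth map $\Xi(x,t):=X(\cdot,t)^{-1}(\pi(x,t))$ satisfies $D\Xi\,\nu=0$. It is constant along the exact trajectories, which are normal, so $\partial_t\Xi=0$ on $\G(t)$. Hence $\partial_t\Xi=\rho\Psi$ with $\Psi$ smooth. Let $Z^m\in S_h^{d+1}$ have nodal values $\Xi(x_i^m,t_m)$. Taylor's formula, as in Step 4 of the proof of Proposition~\ref{prop:step}, gives
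\[
Z^{m+1}-Z^m=\tau I_h(D\Xi\,W^\top+\Psi e^m)+\tau^2\omega^m,\qquad\tn{\omega^m}\lesssim1.
\]
All the meshes are $(h,2K)$-regular, so their norms $\tn\cdot$ are uniformly equivalent. By Proposition~\ref{prop:step}(i), summation yields $\tn{Z^m-Z^0}\lesssim\eps\mu+\eta+\tau\lesssim\eps\mu$.

Extend $X(\cdot,t)$ smoothly to $\R^{d+1}$. Since $x=X(\Xi(x,t),t)+\rho\nu$, we have
\[
\mathcal X^m=I_h\bigl(Q(Z^m-Z^0)\bigr)+I_h(\nu e^m),\qquad Q:=\int_0^1DX\bigl((1-s)Z^0+sZ^m,t_m\bigr)\,ds.
\]
The matrix $Q$ is bounded, and its Lipschitz constant on each simplex is $O(1+\mu)=O(1)$. By \eqref{eq:product}, $\tn{\mathcal X^m}\lesssim\eps\mu=L^2\eta$. This is \eqref{eq:est-flow}, and (i) is proved.

\step{Step 3: Regularity of the mesh.} Let steps $0,\dots,m-1$ be admissible. By \eqref{eq:stretch}, the map $X_h^m$ multiplies lengths in each simplex by factors between $\exp(-t_m(C_*+C_M\mu))$ and its reciprocal. Hence $\G_h^m$ is $(h,K)$-regular, and step $m$ is admissible by Step 1, provided that
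\begin{equation}\label{eq:continue}
K_0\exp\bigl(t_m(C_*+C_M\mu)\bigr)\le K.
\end{equation}
On a regular mesh the form $b$ is positive definite, so the next step is defined. By induction, every step with $t_m\le T$ that satisfies \eqref{eq:continue} is admissible. For (ii), take $K=2K_0$. Since $\mu\lesssim1$, condition \eqref{eq:continue} holds up to a time $T_0>0$ independent of $h$ and $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $K:=K_0\exp((C_*+1)T)$. This fixes $M$ and the constant $C_M$ in \eqref{eq:continue}. If $\tau\ge C_0h^2$, then $\eps/h\ge\sqrt{C_0}$. By \eqref{eq:scales}, we can choose $C_0$ large and $h_0$ small so that $C_M\mu\le1$. Then \eqref{eq:continue} holds for all $t_m\le T$. All the meshes are therefore $(h,K)$-regular, and Theorem~\ref{thm:small}(i) gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
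Fix $h$, and let $\mathbf x$ be the vector of vertices. In terms of the mass and stiffness matrices, \eqref{eq:dziuk} reads $(\mathsf M(\mathbf x)+\tau\mathsf A(\mathbf x))\mathbf V=-\mathsf A(\mathbf x)\mathbf x$. This is a consistent one-step method for the semidiscrete equation, whose right side is smooth on the open set of nondegenerate configurations.

By Theorem~\ref{thm:small}, up to time $T_0$ the iterates stay in a compact subset of this set that is independent of $\tau$. As $\tau\to0$ they converge uniformly to the semidiscrete solution, and the estimates pass to the limit. If that solution is $(h,K)$-regular on $[0,T']$, with $K\ge K_0$, then the iterates are $(h,2K)$-regular there for small $\tau$. We apply Theorem~\ref{thm:small}(i) and let $\tau\to0$ again.
\end{proof}

\appendix

\section{The dual problem on the smooth flow}\label{app:dual}

Let $\partial_t^\circ$ be the time derivative along $X$. Pulled back to $\G(0)$, the problem
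\[
\partial_t^\circ f+\Delta_{\G(t)}f=0\quad(0\le t<t'),\qquad f(\cdot,t')=f_0,
\]
is the backward heat equation for a smooth family of metrics on a closed manifold. We use the following classical bounds; see \cite[Chapter 9]{Fr} and \cite[Chapters 24 and 26]{Chow}. The bounds for the derivatives also follow from the one for $H$ and interior estimates.

\begin{proposition}[Gaussian bounds]
The solution is $f(x,t)=\int_{\G(t')}H(x,t;x',t')f_0(x')\,dx'$. There are $C,c>0$, depending only on the flow, such that the tangential derivatives of $H$ satisfy
\[
|\nabla_x^i\nabla_{x'}^jH|\le C(t'-t)^{-(d+i+j)/2}\exp\Bigl(-\frac{c|x-x'|^2}{t'-t}\Bigr),\qquad i\le2,\ j\le1.
\]
\end{proposition}

Let $f_0$ be an $\ell$-bump at $y$, and put $s:=(t'-t+\ell^2)^{1/2}$. Then
\begin{equation}\label{eq:dual-bounds}
|f|+s|\nabla_\G f|+s^2\bigl(|\nabla_\G^2f|+|\partial_t^\circ f|\bigr)\lesssim(\ell/s)^jg_s
\end{equation}
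for $j=0$, and also for $j=1$ if $f_0$ has mean zero. For $t'-t\ge\ell^2$ this follows by integrating the kernel bounds. When $j=1$, we first subtract $H(x,t;y,t')$ from the kernel. For $t'-t\le\ell^2$, the lengths $s$ and $\ell$ are comparable and the kernel bound gives the estimate for $|f|$. The derivatives are then controlled by the local Schauder estimates up to the terminal time, rescaled by $\ell$.

\section{Regularity estimates in flat domains}\label{app:flat}

The following is a special case of the interior $W^{1,\infty}$ estimate of Schatz and Wahlbin \cite[Theorem 1.2]{SW}. The absence of a logarithm for linear elements goes back to Rannacher and Scott \cite{RS}.

\begin{proposition}[interior $W^{1,\infty}$ stability]\label{prop:flat}
For each $K$ there is $C=C(d,K)$ with the following property. Let a conforming $(h,K)$-regular mesh in $\R^d$ cover $B_{2R}$, where $Ch\le R\le1$. Let $v\in W^{1,\infty}(B_{2R})$, and let $z$ be continuous and piecewise linear. Suppose that $\int\nabla(v-z)\cdot\nabla\psi=0$ for all continuous piecewise linear $\psi$ supported in $B_{2R}$. Then
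\[
\|\nabla z\|_{L^\infty(B_R)}\le C\bigl(\|\nabla v\|_{L^\infty(B_{2R})}+R^{-d/2}\|\nabla z\|_{L^2(B_{2R})}\bigr).
\]
\end{proposition}

In its usual form, the estimate bounds $\|\nabla(v-z)\|_{L^\infty(B_R)}$ by a constant times
\[
\|\nabla(v-\chi)\|_{L^\infty(B_{2R})}+R^{-1}\|v-\chi\|_{L^\infty(B_{2R})}+R^{-1-d/2}\|v-z\|_{L^2(B_{2R})}
\]
for any finite element function $\chi$. To obtain the form above, subtract from $v$ and $z$ their means over $B_{2R}$, take $\chi=0$, and use the Poincar\'e inequality.

\end{document}
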